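\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\C}{\mathbb{C}}
\nc{\Z}{\mathbb{Z}}
\nc{\bbK}{\mathbb{K}}
\nc{\bbF}{\mathbb{F}}
\nc{\bbS}{\mathbb{S}}
\nc{\U}{\mathbf{U}}
\nc{\Ui}{\mathbf{U}^{\imath}}
\nc{\clO}{\mathcal{O}}
\nc{\clT}{\mathcal{T}}
\nc{\clJ}{\mathcal{J}}
\nc{\g}{\mathfrak{g}}
\nc{\frk}{\mathfrak{k}}
\nc{\frh}{\mathfrak{h}}
\nc{\frn}{\mathfrak{n}}
\nc{\frs}{\mathfrak{s}}
\nc{\frt}{\mathfrak{t}}
\nc{\fru}{\mathfrak{u}}
\nc{\frsl}{\mathfrak{sl}}
\nc{\frso}{\mathfrak{so}}
\nc{\frsp}{\mathfrak{sp}}
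\nc{\frgl}{\mathfrak{gl}}
\nc{\Is}{I_{\mathrm{s}}}
\nc{\inv}{^{-1}}
\nc{\ol}{\overline}
\nc{\lm}{\lambda}
\nc{\hf}{\frac{1}{2}}
\nc{\ad}{\on{ad}}
\nc{\tr}{\on{tr}}
\nc{\End}{\on{End}}
\nc{\Hom}{\on{Hom}}
\nc{\Ker}{\on{Ker}}
\nc{\Irr}{\on{Irr}}

\title[Finite-dimensional modules over $\imath$quantum groups]{Finite-dimensional modules over $\imath$quantum groups of arbitrary finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every symmetric pair $(\g,\frk)$ with $\g$ simple, we classify the finite-dimensional irreducible classical weight modules over the associated $\imath$quantum group, and prove that the finite-dimensional classical weight modules are completely reducible. We then remove the condition on weights. We determine exactly when all finite-dimensional modules are completely reducible, and in each such case we classify all finite-dimensional irreducible modules.
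\end{abstract}

\maketitle

\section{Introduction}

Let $\g$ be a complex simple Lie algebra and $\U=U_q(\g)$ its quantum group. The finite-dimensional $\U$-modules are completely reducible, and up to signs the irreducible ones are deformations of the irreducible $\g$-modules. If $\frk\subset\g$ is the fixed point subalgebra of an involution, then Letzter \cite{Le99} deformed $U(\frk)$ to a coideal subalgebra $\Ui\subset\U$, now called an $\imath$quantum group. The algebra $U'_q(\frso_n)$ of Gavrilik and Klimyk \cite{GK91} is an early example. It is a basic problem to describe the finite-dimensional $\Ui$-modules in terms of those of $\frk$.

So far, this problem has been treated one family at a time. Iorgov and Klimyk \cite{IK05} solved it in type AI; see also Wenzl \cite{We20a}. In addition to deformations of $\frso_n$-modules, their list contains nonclassical modules, which have no limit at $q=1$. Molev \cite{M06} treated type AII, and Kolb and Stephens \cite{KS24} the pair $(\frso_{2n},\frso_{2n-1})$. Stroppel and Wang \cite{SW26} studied $(\frgl_4,\frgl_2\oplus\frgl_2)$, and Wang \cite{W26} developed a highest weight framework for the quasi-split type AIII. In arbitrary type, Schl\"osser \cite{S26} classified the one-dimensional modules.

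Watanabe \cite{Wa21} introduced the classical weight modules. These are defined by a condition on the action of a commutative subalgebra $\Ui(\frt')$, which quantizes a part of the Cartan subalgebra of \cite{Le19}. He classified the finite-dimensional irreducible ones in types AI, AII and quasi-split AIII. His method needs a triangular decomposition, which he conjectured in general and established in those cases. The absence of a general classification is pointed out in \cite{Wa24}, \cite{SW26} and \cite{S26}.

In this paper, we prove the following. The base field is the algebraic closure $\bbK$ of $\C(q)$, and $\bbK_1\subset\bbK$ is the subring of power series in $q-1$.

\begin{enumerate}
\item[(A)] \emph{In every type, the finite-dimensional classical weight modules are completely reducible, and the irreducible ones have irreducible classical limits. They are parametrized by the dominant integral weights of $[\frk,\frk]$, together with an element of $\bbK_1$ when $\frk$ is not semisimple} (Theorem \ref{main A}).
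\item[(B)] \emph{All finite-dimensional $\Ui$-modules are completely reducible if and only if $\frk$ is semisimple and $(\g,\frk)$ is neither $(F_4,\frsp_6\oplus\frsl_2)$ nor $(\frso_{2n+1},\frso_p\oplus\frso_{2n+1-p})$ with $3\le p\le n$} (Theorem \ref{main B}).
\item[(C)] \emph{Whenever complete reducibility holds, we classify all finite-dimensional irreducible modules. Up to sign twists, each is either a classical weight module or is attached to a spin module $V$ of $\frk$. In the second case its dimension is $2^{-r}\dim V$, with $r$ read off from the Satake diagram} (Theorem \ref{main C}).
\end{enumerate}
For instance, (C) applies to all pairs with $\g$ of type $E_8$ or $G_2$. We do not classify the irreducible modules other than classical weight modules for the pairs excluded in (B). The triangular decomposition conjecture of \cite{Wa21} is neither used nor proved here.

Our main tool is a criterion for a module to have a classical limit (Theorem \ref{lattice}): it is enough that the eigenvalues of the generators have no pole at $q=1$. A parity argument shows that classical weight modules satisfy this criterion, even when $\frt'$ is much smaller than a Cartan subalgebra. We can then use the fact that $U(\frk)$ has no nontrivial formal deformation, which was applied to $\imath$quantum groups by De Commer, Neshveyev, Tuset and Yamashita \cite[Proposition C.3]{DNTY23}. Classical limits were already used to prove complete reducibility in \cite{Wa21} and \cite{KS24}, where the lattices come from highest weight vectors.

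For (C), we show that a nonclassical module becomes a classical weight module for the parameter $-q$ after tensoring with a Clifford module. Sign twists relating $q$ and $-q$ are well known for quantum groups; see e.g.\ \cite{CFLW14}. In type AI, the link between nonclassical modules and half-integral highest weights goes back to Iorgov and Klimyk, and the parameter $-q$ appears together with Clifford algebras in \cite{We20b}.

The paper has four further sections. Section \ref{QSP} fixes notation and describes an integral form of $\Ui$. We prove (A) in Section \ref{CWM}, and (C) in Section \ref{NCM}. In Section \ref{CR}, we construct the nonsplit extensions needed for (B).

\section{$\imath$quantum groups}\label{QSP}

\subsection{Quantum symmetric pairs}
Set $\hbar:=q-1$. We embed $\bbK$ into the algebraically closed field $\bbF:=\bigcup_{n\ge1}\C((\hbar^{1/n}))$, and denote the $\hbar$-adic valuation by $\on{val}$. Set
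$$
\widehat{\clO}:=\{a\in\bbF\mid \on{val}(a)\ge0\},\qquad \clO:=\bbK\cap\widehat{\clO},\qquad \bbK_1:=\bbK\cap\C[[\hbar]].
$$
The ring $\bbK_1$ is the henselization of $\C[\hbar]_{(\hbar)}$. We write $\ol a$ for the constant term of $a\in\widehat\clO$, and choose $q^{1/2}\in\bbK_1$ with constant term $1$.

Our conventions are those of \cite{Wa21}. Let $(a_{i,j})_{i,j\in I}$ be the Cartan matrix of $\g$, and $Q$ the root lattice, with $(\alpha_i,\alpha_j)=d_ia_{i,j}$ and $\min_i d_i=1$. For $l\in\bbK^\times$ and $n\in\hf\Z$, set
$$
q_i:=q^{d_i},\qquad [l;n]_i:=\frac{q_i^nl-q_i^{-n}l\inv}{q_i-q_i\inv},\qquad [n]_i:=[1;n]_i.
$$
The $\bbK$-algebra $\U$ has generators $E_i,F_i,K_i^{\pm1}$, with
$$
\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad \Delta(F_i)=1\otimes F_i+F_i\otimes K_i\inv.
$$
Thus $\ad(E_i)(x)=E_ix-K_ixK_i\inv E_i$. We denote the quantum Serre polynomials by $S_{i,j}(x,y)$.

Let $(I,I_\bullet,\tau)$ be a Satake diagram with $I_\circ:=I\setminus I_\bullet\ne\emptyset$, and $w_\bullet$ the longest element for $I_\bullet$. The involution $\theta=-w_\bullet\tau$ acts on $Q$. Its fixed lattice $Q^\theta$ is the direct summand spanned by $\alpha_i$ ($i\in I_\bullet$) and $\alpha_i-\alpha_{\tau(i)}$ ($i\in I_\circ$). For $i\in I_\circ$, choose $\varsigma_i\in\bbK_1^\times$ such that $\ol{\varsigma_{\tau(i)}}=(-1)^{\langle2\rho_\bullet^\vee,\alpha_i\rangle}\ol{\varsigma_i}$, and $\varsigma_{\tau(i)}=\varsigma_i$ if $(\alpha_i,\theta\alpha_i)=0$. Here $2\rho_\bullet^\vee$ is the sum of the positive coroots for $I_\bullet$. With $T_{w_\bullet}$ Lusztig's automorphism, set
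$$
\begin{array}{lll}
B_i:=F_i+\varsigma_iT_{w_\bullet}(E_{\tau(i)})K_i\inv, & k_i:=K_iK_{\tau(i)}\inv & (i\in I_\circ),\\[2pt]
B_i:=F_i, & k_i:=K_i & (i\in I_\bullet),
\end{array}
$$
and $H_i:=(k_i-1)/(q_i-1)$. The $\imath$quantum group $\Ui$ is the right coideal subalgebra of $\U$ generated by
\begin{equation}\label{generators}
B_i,\ k_i^{\pm1},\ H_i\quad(i\in I),\qquad E_i\quad(i\in I_\bullet).
\end{equation}
The nonstandard $\imath$quantum groups have the same presentation, so we need not consider them separately.

Let $\U_\bullet$ be the quantum group of $I_\bullet$, and $\mathbf M$ the subalgebra generated by $E_i$ ($i\in I_\bullet$) and $K_\mu$ ($\mu\in Q^\theta$). Weights of elements of $\Ui$ refer to conjugation by these $K_\mu$. We use the following results; see \cite{Le03} and \cite[Lemma 3.5, Proposition 6.2, Section 7]{Ko14}.

\begin{enumerate}
\item[(U1)] Let $\clJ$ be a set of words in $I$ such that the monomials $F_J$, $J\in\clJ$, form a basis of $\U^-$. Then the monomials $B_J$, $J\in\clJ$, form a basis of the right $\mathbf M$-module $\Ui$.
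\item[(U2)] For $i\in I_\circ$, the module $\ad(\U_\bullet)(E_{\tau(i)})$ is irreducible, with lowest weight vector $E_{\tau(i)}$ and highest weight vector $T_{w_\bullet}(E_{\tau(i)})$. Hence the latter is a nonzero multiple of an element
$$
X_i=\ad(E_{j_1}\cdots E_{j_s})(E_{\tau(i)}),\qquad j_1,\dots,j_s\in I_\bullet.
$$
\item[(U3)] $\Ui$ is presented by the relations of $\mathbf M$, together with
$$
K_\mu B_i=q^{-(\mu,\alpha_i)}B_iK_\mu,\qquad [E_i,B_j]=\delta_{i,j}[k_i;0]_i,\qquad S_{i,j}(B_i,B_j)=C_{i,j}\ \ (i\ne j).
$$
Here $C_{i,j}$ is a combination of shorter monomials in $B_i,B_j$ with coefficients in $\mathbf M$, of the same weight as the left-hand side. If $I_\bullet=\emptyset$ and $a_{i,\tau(i)}=0$, then $[B_{\tau(i)},B_i]=\varsigma_i[k_i;0]_i$.
\end{enumerate}

Let $\eta_i=\eta_{\tau(i)}\in\bbK^\times$, with $\eta_i=1$ on $I_\bullet$. The automorphism $E_i\mapsto\eta_iE_i$, $F_i\mapsto\eta_i\inv F_i$, $K_i\mapsto K_i$ of $\U$ identifies $\Ui$ with the algebra having parameters $\eta_i^2\varsigma_i$, and sends $B_i$ to $\eta_i\inv B_i$. We call this a \emph{rescaling}.

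\subsection{Split vertices}
Set
$$
\Is:=\{j\in I\mid\theta\alpha_j=-\alpha_j\}.
$$
These are the $\tau$-fixed white vertices with no black neighbor. If $i\notin\Is$, then $B_i$ has nonzero weight, since $(\alpha_i+\theta\alpha_i,\alpha_i)\ne0$. After a rescaling by units of $\bbK_1$, we may and do assume that $\varsigma_j=q_j\inv$ for all $j\in\Is$. For such $j$, we have
$$
\Delta(B_j)=B_j\otimes K_j\inv+1\otimes B_j.
$$

Let $\mathsf L_j$ and $\mathsf R_j$ be the left and right multiplications by $B_j$. Set $P_{j,0}(x,y):=x-y$, and
$$
P_{j,k}(x,y):=x^2-(q_j^k+q_j^{-k})xy+y^2-[k]_j^2\qquad(k\ge1).
$$
For $j\in\Is$ and $i\ne j$, the relation $S_{j,i}(B_j,B_i)=C_{j,i}$, which is listed in \cite[Section 2.2]{Wa21}, factors as
\begin{equation}\label{Serre}
\prod_{0\le k\le -a_{j,i},\ k\equiv a_{j,i}\ (2)}P_{j,k}(\mathsf L_j,\mathsf R_j)\,B_i=0.
\end{equation}
We will use the elementary identities
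\begin{gather}
P_{j,k}(x,[l;0]_j)=(x-[l;k]_j)(x-[l;-k]_j)\qquad(k\ge1),\label{roots}\\
[l;0]_j=[l';0]_j\iff l=l'\ \text{ or }\ ll'=-1.\label{coincide}
\end{gather}

The table in \cite{Wa21} attaches to each Satake diagram a set $I_\otimes\subset\Is$ of mutually nonadjacent marked vertices. (It is empty in type EIII, as the diagram drawn there shows.) The following can be read off from that table. In simply-laced types all roots are considered long.

\begin{enumerate}
\item[(T1)] If $\Is\ne\emptyset$, then $\Is$ is connected, and $I_\otimes$ contains a vertex whose root is long. Hence each vertex of $\Is$ can be reached from $I_\otimes$ by steps $j\to i$ inside $\Is$ with $a_{j,i}=-1$.
\item[(T2)] Suppose that $\frk$ is semisimple. Then $|\Is|\ne1$. If moreover $i\in I_\circ$ and $\tau(i)\ne i$, then $I_\bullet=\emptyset$ and $a_{i,\tau(i)}=0$.
\end{enumerate}

\subsection{Classical limit}
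Let $\U_{\bbK_1}$ be the $\bbK_1$-subalgebra of $\U$ generated by all $E_i$, $F_i$, $K_\mu$ and $(K_\mu-1)/\hbar$. It has a triangular decomposition, and $\U_{\bbK_1}/\hbar\U_{\bbK_1}=U(\g)$; see \cite[Chapter 3]{HK02}. We write $\ol x$ for the image of $x$ in $U(\g)$, and $b_i:=\ol{B_i}$. The Lie algebra $\frk$ is generated by $b_i,\ol{H_i}$ ($i\in I$) and $\ol{E_i}$ ($i\in I_\bullet$). It is reductive, and its center has dimension at most one.

Set $\Ui_{\bbK_1}:=\Ui\cap\U_{\bbK_1}$. Let $\mathbf M_{\bbK_1}$ be the $\bbK_1$-algebra generated by $E_i$ ($i\in I_\bullet$) and all $k_i^{\pm1},H_i$. By Nakayama's lemma, we can choose $\clJ$ in (U1) so that the $F_J$ form a $\bbK_1$-basis of $\U^-_{\bbK_1}$. Let $\deg J$ be the number of white letters of $J$. The spaces $\U_{\le d}:=\bigoplus_{\deg J\le d}F_J\U^+\U^0$ form an algebra filtration of $\U$.

\begin{lem}\label{form}
We have $\Ui_{\bbK_1}\cap\U_{\le d}=\bigoplus_{\deg J\le d}B_J\mathbf M_{\bbK_1}$. Consequently:
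\begin{enumerate}
\item $\Ui_{\bbK_1}$ is generated over $\bbK_1$ by the elements \eqref{generators}, and $\Ui_{\bbK_1}/\hbar\Ui_{\bbK_1}=U(\frk)$.
\item If the monomials of $S_{i,j}$ have $d$ white letters, then $S_{i,j}(B_i,B_j)\in\sum_{\deg J<d}B_J\mathbf M_{\bbK_1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Sending the white $E_i$ to zero and projecting $Q$ onto $Q^\theta$ defines a linear retraction $\U^+\otimes\U^0\to\mathbf M$. It maps the $\bbK_1$-form into $\mathbf M_{\bbK_1}$. Hence $\mathbf M\cap\U_{\bbK_1}=\mathbf M_{\bbK_1}$.

Let $x=\sum_JB_Jm_J\in\U_{\bbK_1}\cap\U_{\le d}$ with $m_J\in\mathbf M$, and let $e$ be the largest degree of a word with $m_J\ne0$. Since $B_J-F_J\in\U_{\le\deg J-1}$, we have $x\equiv\sum_{\deg J=e}F_Jm_J$ modulo $\U_{\le e-1}$. Thus $e\le d$, and $m_J\in\mathbf M_{\bbK_1}$ when $\deg J=e$. Subtracting these terms and using induction on $e$, we obtain the equality.

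This gives the generators in (1). The quotient $\Ui_{\bbK_1}/\hbar\Ui_{\bbK_1}$ embeds into $U(\g)$, and their limits generate $U(\frk)$. For (2), note that $S_{i,j}(B_i,B_j)\equiv S_{i,j}(F_i,F_j)=0$ modulo $\U_{\le d-1}$.
\end{proof}

\section{Classical weight modules}\label{CWM}

From now on, all $\Ui$-modules are finite-dimensional. Let $\Ui(\frt')$ be the commutative subalgebra generated by $k_i^{\pm1}$ ($i\in I$) and $B_j$ ($j\in I_\otimes$). Let $\frt'\subset\frk$ be the span of the corresponding $\ol{H_i}$ and $b_j$.

\subsection{Eigenvalues}

\begin{defi}[\cite{Wa21}]
A $\Ui$-module is a \emph{classical weight module} if $H_i$ ($i\in I$) and $B_j$ ($j\in I_\otimes$) act diagonalizably with eigenvalues in $\bbK_1$.
\end{defi}

As in \cite{Wa21}, we write the eigenvalues of $B_j$ in the form $[l;0]_j$.

\begin{lem}\label{strings}
Let $M$ be a $\Ui$-module, $j\in\Is$ and $l\in\bbK^\times$. Let $M^n$ be the generalized eigenspace of $B_j$ for $[l;n]_j$. Then $\sum_{n\in\Z}M^n$ is a submodule.

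In particular, if $M$ is irreducible, then for each $j\in\Is$ there is $l_j\in\bbK^\times$ such that all eigenvalues of $B_j$ are of the form $[l_j;n]_j$, $n\in\Z$. In this case, the following hold.
\begin{enumerate}
\item If $l_j^2\notin-q_j^{\Z}$, then $B_j$ is diagonalizable.
\item If both $x$ and $-x$ are eigenvalues of $B_j$ for some $x\in\bbK$, then $l_j^2\in q_j^{\Z}$.
\item If $l_j^2\notin-q_j^{2\Z+1}$, $i\in\Is$, and $a_{j,i}$ is odd, then $l_i^2\in q_i^{\Z}$.
\end{enumerate}
\end{lem}

\begin{proof}
The element $B_j$ commutes with $\mathbf M$. For $i\ne j$ and $a:=-a_{j,i}$, equations \eqref{Serre} and \eqref{roots} give
\begin{equation}\label{shift}
B_iM^n\subset M^{n-a}+M^{n-a+2}+\dots+M^{n+a}.
\end{equation}
This proves the first assertion. Now let $M$ be irreducible and $l=l_j$. By \eqref{coincide}, for $m\ne n$ we have $[l;m]_j=[l;n]_j$ only if $l^2=-q_j^{-m-n}$.

(1) If $u$ is an eigenvector of $B_j$, then by \eqref{Serre} the vector $B_iu$ is killed by a polynomial in $B_j$ with distinct roots. Hence the sum of the eigenspaces is a nonzero submodule.

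(2) We have $[l;m]_j=-[l;n]_j=[l\inv;-n]_j$ for some $m,n\in\Z$. Since $q_j^{m-n}\ne-1$, \eqref{coincide} gives $l^2=q_j^{-m-n}$.

(3) By the hypothesis, $M$ is the direct sum of $\sum_{n\text{ even}}M^n$ and $\sum_{n\text{ odd}}M^n$. By \eqref{shift}, $B_i$ maps each summand into the other. Hence $B_i$ is conjugate to $-B_i$, and (2) applies to $B_i$.
\end{proof}

We record two simple facts. First, suppose that $[l;0]_j\in\clO$. Then $l\in\clO^\times$ and $\ol l=\pm1$, so $l^2\notin-q_j^\Z$. Moreover, the elements $[l;n]_j=q_j^n[l;0]_j+[n]_jl\inv$ lie in $\clO$ and have pairwise distinct limits. Second, if $l^2=q_j^k$ with $k\in\Z$, then $[l;n]_j=\pm[n+\frac k2]_j\in\bbK_1$.

\begin{prop}\label{integral}
On a classical weight module, the eigenvalues of $B_j$ lie in $\clO$ for every $j\in\Is$.
\end{prop}

\begin{proof}
Pass to a composition factor, and apply Lemma \ref{strings} (3) along the paths in (T1).
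\end{proof}

\begin{prop}\label{K1 form}
Let $M$ be an irreducible $\Ui$-module with a basis in which $\Ui_{\bbK_1}$ acts by matrices over $\bbK_1$. Then $M$ is a classical weight module.
\end{prop}

\begin{proof}
All eigenvalues of $H_i$ and $B_j$ lie in $\clO$. Let $\kappa$ be an eigenvalue of $k_i$. The sum of the eigenspaces of $k_i$ for the values $q^n\kappa$ is a submodule, so it equals $M$. Hence $\tr k_i=u\kappa$ with $u\in\bbK_1$ and $\ol u=\dim M$. Therefore $\kappa\in\bbK_1$.

For $j\in I_\otimes$, the operator $B_j$ is diagonalizable by Lemma \ref{strings} (1). We have $(q_j-q_j\inv)\tr B_j=ul_j-u'l_j\inv$ for some $u,u'\in\bbK_1$ with limit $\dim M$. This is a quadratic equation for $l_j$ whose reduction has the simple roots $\pm1$. Hence $l_j\in\bbK_1$ by Hensel's lemma. Thus the eigenvalues of $H_i$ and $B_j$ lie in $\clO\cap\C((\hbar))=\bbK_1$.
\end{proof}

\subsection{Specializable modules}
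A \emph{lattice} in a $\bbK$-vector space is the $\clO$-span of a basis. We call a $\Ui$-module $M$ \emph{specializable} if it has a lattice stable under $\Ui_{\bbK_1}$. The reduction $\ol M$ of such a lattice modulo the maximal ideal of $\clO$ is a $\frk$-module. The traces of $U(\frk)$ on $\ol M$, and hence its composition factors, do not depend on the lattice.

\begin{theo}\label{lattice}
A $\Ui$-module $M$ is specializable if and only if the eigenvalues of $H_i$ $(i\in I)$ and $B_j$ $(j\in\Is)$ lie in $\clO$. In particular, every classical weight module is specializable.
\end{theo}

\begin{proof}
The condition is clearly necessary, and the last assertion follows from the first by Proposition \ref{integral}. For sufficiency we may assume that $M$ is irreducible. Indeed, if finitely many block triangular matrices have diagonal blocks over $\clO$, then conjugation by a suitable block scalar matrix puts all their entries in $\clO$.

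\emph{Step 1.} Let $L\subset\End M$ be the $\clO$-algebra generated by $E_i,F_i$ ($i\in I_\bullet$) and all $k_i^{\pm1},H_i$. The $K_\mu$ have finitely many joint eigenvalues on $M$. So all sufficiently long monomials in the $E_i$, or in the $F_i$, vanish. The commuting operators $k_i^{\pm1},H_i$ are integral over $\clO$. By the triangular decomposition, $L$ is a finitely generated $\clO$-module.

Also, $B_i$ is nilpotent for $i\notin\Is$, because it has nonzero weight. Thus the eigenvalues of every $B_i$ lie in $\clO$.

\emph{Step 2.} Choose a finite set $\mathcal G$ spanning $\sum_{i\in I_\circ}LB_iL$ over $\clO$. By \cite[Theorem 3.4]{P76}, there is $n_0$ such that the trace of any word in $\mathcal G$ is a polynomial with rational coefficients in the traces of words of length at most $n_0$. This polynomial can be taken homogeneous with respect to the length. Let $e\ge0$ be the least rational number such that
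$$
e|w|+\on{val}(\tr w)\ge0\quad\text{for all words $w$ in $\mathcal G$ with }1\le|w|\le n_0.
$$
Then the same inequality holds for all words.

Let $L_e$ be the $\clO$-algebra generated by $L$ and $\hbar^eB_i$ ($i\in I_\circ$). All its elements have trace in $\clO$. By Burnside's theorem, $L_e$ contains a basis of $\End M$. Hence it lies in the $\clO$-span of the dual basis for the trace form, so the valuations of its matrix entries are bounded below. Its finitely many generators are defined over a discretely valued field $\bbK\cap\C((\hbar^{1/n}))$. It follows that $L_e$ preserves a lattice. If $e=0$, we are done.

\emph{Step 3.} Suppose that $e>0$. Let $M'$ be the reduction of this lattice, and denote the induced operators by a bar. Set $x_i:=\ol{\hbar^eB_i}$ for $i\in I_\circ$, and $x_i:=\ol{F_i}$ for $i\in I_\bullet$. All $x_i$ are nilpotent by Step 1. We have $\ol{k_i}=1$, $[\ol{H_i},x_j]\in\C x_j$, and $[\ol{E_i},x_j]=\delta_{i,j}\ol{H_i}$ for $i\in I_\bullet$.

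By Lemma \ref{form} (2), the operator $\hbar^{de}S_{i,j}(B_i,B_j)$ lies in $\hbar^eL_e$. Hence the $x_i$ satisfy the classical Serre relations, and they generate a nilpotent Lie algebra $\frn$. By Lie's theorem, the $x_i$ are simultaneously triangular. Since they are nilpotent, $\frn$ consists of nilpotent operators.

Let $\fru$ be the ideal of $\frn$ generated by $x_i$ ($i\in I_\circ$). Let $\frs$ be the Lie algebra generated by $\frn$, the $\ol{H_i}$ and the $\ol{E_i}$. The relations above and induction on the length of a bracket show that $\fru$ is stable under $\ad\ol{H_i}$ and $\ad\ol{E_i}$. So $\fru$ is an ideal of $\frs$ consisting of nilpotent operators. By Engel's theorem, it kills every composition factor of the $\frs$-module $M'$.

Therefore, for each nonempty word $w$ in $\mathcal G$, the operator $\hbar^{e|w|}w$ has trace zero on $M'$. This means that $e|w|+\on{val}(\tr w)>0$, which contradicts the minimality of $e$.
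\end{proof}

\subsection{Classification}\label{deformation}
Let $P^+$ be the set of dominant integral weights of $\frk':=[\frk,\frk]$, and $V(\lm)$ the irreducible $\frk'$-module of highest weight $\lm\in P^+$.

If $\frk$ is not semisimple, we fix
$$
Z\in\{H_i\mid i\in I\}\cup\{B_j\mid j\in I_\otimes\}\quad\text{with}\quad\ol Z\notin\frk'.
$$
Such an element exists. Indeed, the generators of $\frk$ of nonzero weight lie in $\frk'$. For $i\in\Is\setminus I_\otimes$, (T1) and \eqref{Serre} give $b_i=[b_j,[b_j,b_i]]\in\frk'$ for some $j$. Let $z$ be the central element of $\frk$ such that $\ol Z\in z+\frk'$.

\begin{theo}\label{main A}
Let $(\g,\frk)$ be any symmetric pair with $\g$ simple.
\begin{enumerate}
\item Every finite-dimensional classical weight module is completely reducible.
\item If $M$ is an irreducible classical weight module, then $\ol M$ is irreducible. Let $\lm(M)\in P^+$ denote its highest weight as a $\frk'$-module.
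\item If $\frk$ is semisimple, then $M\mapsto\lm(M)$ is a bijection from the isomorphism classes of irreducible classical weight modules to $P^+$. Moreover, every specializable module is a classical weight module.
\item If $\frk$ is not semisimple, then $M\mapsto(\lm(M),\tr_M(Z)/\dim M)$ is a bijection from the isomorphism classes of irreducible classical weight modules to $P^+\times\bbK_1$.
\end{enumerate}
\end{theo}

\begin{proof}
When $\frk$ is semisimple, everything below concerning $z$, $Z$, $c$ and $f_\lm$ is to be omitted.

\emph{Step 1: rigidity.} By Lemma \ref{form}, the $\hbar$-adic completion $\widehat{\U}^\imath$ of $\Ui_{\bbK_1}$ is a topologically free deformation of $U(\frk)$ over $\C[[\hbar]]$. The adjoint module $U(\frk)$ is a direct sum of finite-dimensional irreducible modules. The nontrivial ones have no cohomology \cite[Theorem 10]{HS53}. Also, $H^2(\frk,\C)=0$, since the center of $\frk$ has dimension at most one. Thus $H^2(\frk,U(\frk))=0$. By \cite[Section XVIII.2]{Ka95}, there is an isomorphism of $\C[[\hbar]]$-algebras
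$$
\Phi:U(\frk)[[\hbar]]\to\widehat{\U}^\imath
$$
which is the identity modulo $\hbar$.

Let $R=\C[[\hbar^{1/n}]]$. A representation of $\Ui_{\bbK_1}$ on $R^N$ extends by continuity to $\widehat{\U}^\imath$. Via $\Phi$, it is therefore the same thing as a representation of $\frk$ on $R^N$. The images of $\Ui_{\bbK_1}$ and of $U(\frk)$ have the same $R$-span, because every $R$-submodule of $\End_R(R^N)$ is closed.

Hence, if $M$ is specializable, then $M_\bbF:=\bbF\otimes_\bbK M$ is an $\bbF\otimes\frk$-module, and the two structures have the same submodules. Applying this to direct sums, we see that they also have the same homomorphisms. As $\bbK$ is algebraically closed, irreducibility, complete reducibility and isomorphism can all be tested over $\bbF$.

\emph{Step 2: irreducible modules.} Let $M$ be irreducible and specializable. Then $M_\bbF\simeq\bbF\otimes V(\lm)$ for some $\lm\in P^+$, with $z$ acting by a scalar $c\in\widehat\clO$. Comparing the traces of $U(\frk')$, we get $\ol M\simeq V(\lm)$. This proves (2).

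Write $\Phi\inv(Z)=\sum_k\hbar^ku_k$ with $u_k\in U(\frk)$, so that $u_0=\ol Z$. Letting $z$ act on $V(\lm)$ by a variable $x$, set
$$
f_\lm(x):=\frac1{\dim V(\lm)}\sum_k\hbar^k\tr_{V(\lm)}(u_k)\ \in\ x+\hbar\,\C[x][[\hbar]].
$$
Then $\tr_M(Z)/\dim M=f_\lm(c)$. By Hensel's lemma, $f_\lm$ is a bijection of each ring $\C[[\hbar^{1/n}]]$. Hence the data in (3) or (4) determine $M$ among the irreducible specializable modules.

\emph{Step 3: existence.} Let $\lm\in P^+$ and $a\in\bbK_1$, and set $c:=f_\lm\inv(a)\in\C[[\hbar]]$. Letting $z$ act by $c$, we obtain a representation of $\Ui_{\bbK_1}$ on $V(\lm)[[\hbar]]$. The matrix entries of the generators \eqref{generators} satisfy a system of polynomial equations over $\bbK_1$, which expresses the relations of $\Ui_{\bbK_1}$ and the equation $\tr Z=a\dim V(\lm)$. Finitely many of these equations imply the others, as $\bbK_1$ is noetherian.

By Artin approximation \cite[Theorem 1.10]{Ar69}, a solution of such a system in $\C[[\hbar]]$ is congruent modulo $\hbar$ to a solution in $\bbK_1$. The resulting $\Ui$-module is irreducible, because its reduction is. It is a classical weight module by Proposition \ref{K1 form}. This proves the bijections in (3) and (4).

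\emph{Step 4: complete reducibility.} Suppose that $\frk$ is semisimple. By Step 1 and Weyl's theorem, every specializable module is completely reducible. Its irreducible summands are specializable by Theorem \ref{lattice}. By Steps 2 and 3, they are classical weight modules.

Suppose that $\frk$ is not semisimple, and let $M$ be a classical weight module. It suffices to show that $z$ is diagonalizable on $M_\bbF$. If not, $M_\bbF$ has a submodule $\bbF[\epsilon]\otimes V(\lm)$, where $\epsilon^2=0$, on which $z$ acts by $c+\epsilon$ for some $c\in\widehat\clO$. The operator $Z$ is $\bbF[\epsilon]$-linear on this submodule, and its trace over $\bbF[\epsilon]$ is
$$
\dim V(\lm)\cdot(f_\lm(c)+f'_\lm(c)\epsilon),\qquad\text{where }\ol{f_\lm'(c)}=1.
$$
On the other hand, $Z$ is diagonalizable over $\bbF$. Its eigenspaces are direct summands over $\bbF[\epsilon]$, hence free. So this trace lies in $\bbF$, which is a contradiction.
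\end{proof}

\begin{cor}
Let $M$ be an irreducible classical weight module. The joint eigenspaces of $\Ui(\frt')$ on $M$ correspond bijectively, with the same dimensions, to the $\frt'$-weight spaces of $\ol M$. Hence these dimensions are given by Weyl's character formula for $\frk$.
\end{cor}

\begin{proof}
The eigenvalues of $k_i$ have the form $q^n\kappa$, and those of $B_j$ the form $[l_j;n]_j$. So distinct eigenvalues of $H_i$, or of $B_j$, have distinct limits.
\end{proof}

\section{Nonclassical modules}\label{NCM}

Throughout this section, $\frk$ is semisimple.

\subsection{Sign twists}\label{signs}
By (T2) and (U3), each $k_i\ne1$ is the Cartan element of a quantum $\frsl_2$-triple in $\Ui$. Hence it acts diagonalizably on every module, with eigenvalues in $\pm q^\Z$. So every module is a direct sum of submodules of \emph{type} $\varepsilon\in\Hom(Q^\theta,\{\pm1\})$, on which each $K_\mu$ has eigenvalues in $\varepsilon(\mu)q^\Z$.

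Extend $\varepsilon$ to $Q$. The automorphism $K_\mu\mapsto\varepsilon(\mu)K_\mu$, $E_i\mapsto\varepsilon(\alpha_i)E_i$, $F_i\mapsto F_i$ of $\U$ changes $\varsigma_i$ into $\varepsilon(\alpha_i+\theta\alpha_i)\varsigma_i$. By (T2), a rescaling undoes this change. We thus obtain an automorphism $\phi_\varepsilon$ of $\Ui$ which interchanges the types $\varepsilon$ and $1$.

A module of type $1$ is graded by $\Lambda:=\Hom(Q^\theta,\Z)$, with $K_\mu$ acting on $M_\lm$ by $q^{\lm(\mu)}$. The group $\Sigma:=\{\pm1\}^{\Is}$ acts on $\Ui$ by the rescalings $B_j\mapsto s_jB_j$, and likewise on $\frk$. We write $M^s$ for the twist of $M$ by $s\in\Sigma$.

\begin{defi}
Suppose that $\Is\ne\emptyset$. A $\Ui$-module of type $1$ is a \emph{spin} module (resp., a \emph{nonclassical} module) if, for all $j\in\Is$, every eigenvalue $[l;0]_j$ of $B_j$ satisfies $l^2\in q_j^{2\Z+1}$ (resp., $l^2\in-q_j^{2\Z+1}$). A $\frk$-module is a \emph{spin} module if all eigenvalues of all $b_j$, $j\in\Is$, lie in $\hf+\Z$.
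\end{defi}

Until the end of Subsection \ref{minus q}, we assume that
\begin{equation}\label{star}
\Is\ne\emptyset,\quad\text{and $\g$ is simply-laced or of type $G_2$.}
\end{equation}
Then all $d_i$ are odd, and $a_{i,j}$ is odd whenever $i$ and $j$ are adjacent.

\begin{prop}\label{dichotomy}
An irreducible module $M$ of type $1$ is either nonclassical or a classical weight module. In the second case, $M$ is a spin module if and only if $\ol M$ is.
\end{prop}

\begin{proof}
Suppose that $l_j^2\notin-q_j^{2\Z+1}$ for some $j\in\Is$. The diagram $\Is$ is connected and has at least two vertices. So repeated use of Lemma \ref{strings} (3) gives $l_i^2\in q_i^\Z$ for all $i\in\Is$, including $i=j$. The eigenvalues of $B_i$ are then of the form $[m]_i$ with $m\in\hf\Z$, and $\ol{[m]_i}=m$. Now apply Theorems \ref{lattice} and \ref{main A} (3).
\end{proof}

\subsection{Changing the sign of $q$}\label{minus q}
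Define $\pi:Q\to\Lambda$ by $\pi(\nu)(\mu)=(\mu,\nu)$. Its kernel is $\{\nu\mid\theta\nu=-\nu\}$. For $i\in I_\circ$, set $\nu_i:=\alpha_i-\theta\alpha_i$. Let $I'$ be a set of representatives of the $\tau$-orbits in $I_\circ\setminus\Is$.

\begin{lem}\label{kernel}
The elements $\alpha_j$ $(j\in\Is)$ and $\nu_i$ $(i\in I')$ form a $\Z$-basis of $\Ker\pi$.
\end{lem}

\begin{proof}
This is clear if $I_\bullet=\emptyset$. Otherwise $\tau$ fixes every white vertex, by (T2). The given elements are linearly independent, and $\nu=\sum_ic_i\alpha_i\in\Ker\pi$ satisfies $2\nu=\sum_{i\in I_\circ}c_i\nu_i$. So it suffices to check that the $\nu_i$, $i\in I'$, are linearly independent in $Q/2Q$.

Only three cases occur under our assumptions. In the Bourbaki numbering, these classes are $\alpha_{n-1}+\alpha_n$ for $(\frso_{2n},\frso_p\oplus\frso_{2n-p})$; they are $\alpha_2+\alpha_5$ and $\alpha_5+\alpha_7$ in type EVI; and they are $\alpha_2+\alpha_5$ and $\alpha_2+\alpha_3$ in type EIX.
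\end{proof}

After rescaling the $B_i$ with $i\notin\Is$, which affects none of the notions above, we may realize $\Ui$ in $\U$ by
$$
B_i=F_i+q_i\inv X_iK_i\inv\qquad(i\in I_\circ),
$$
with $X_i$ as in (U2). Define $\U_{-q}$ and $\Ui_{-q}$ by the same formulas with $-q$ in place of $q$. We fix a field automorphism of $\bbK$ over $\C$ sending $q$ to $-q$. It transports all our definitions and results to $\Ui_{-q}$.

Let $\Gamma$ be the algebra generated by invertible elements $\gamma_i$ ($i\in I$) and the group $\{\sigma_\mu\mid\mu\in Q/2Q\}$, subject to
$$
\gamma_i\gamma_j=(-1)^{a_{i,j}}\gamma_j\gamma_i,\qquad\sigma_\mu\gamma_j=(-1)^{(\mu,\alpha_j)}\gamma_j\sigma_\mu.
$$
It has the basis $\{\gamma_\nu\sigma_\mu\}$, where $\gamma_\nu$ is an ordered monomial of degree $\nu\in Q$. Set $\sigma_i:=\sigma_{\alpha_i}$ and $\delta_i:=-\gamma_i\inv\sigma_i$. Then
\begin{equation}\label{delta}
\delta_i\gamma_j=\gamma_j\delta_i,\qquad\delta_i\delta_j=(-1)^{a_{i,j}}\delta_j\delta_i,\qquad\delta_i\gamma_i=-\sigma_i.
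\end{equation}
For $i\in I_\circ$, with $j_1,\dots,j_s$ as in (U2), set
$$
z_i:=\delta_{j_1}\cdots\delta_{j_s}\delta_{\tau(i)}\delta_i=\pm\gamma_{\nu_i}\inv\sigma_{\alpha_i+\theta\alpha_i}.
$$
We have $z_j=\gamma_j^{-2}$ for $j\in\Is$, and $z_i=z_{\tau(i)}$ by (T2).

\begin{lem}\label{Psi}
There is a $\bbK$-algebra homomorphism $\Psi:\U_{-q}\to\U\otimes\Gamma$ such that
$$
\Psi(E_i)=E_i\otimes\delta_i,\qquad\Psi(F_i)=F_i\otimes\gamma_i,\qquad\Psi(K_i)=K_i\otimes\sigma_i.
$$
For $i\in I_\circ$, we have $\Psi(B_i)=F_i\otimes\gamma_i+q_i\inv X_iK_i\inv\otimes z_i\gamma_i$.
\end{lem}

\begin{proof}
Since $d_i$ is odd, $q_i$ is replaced by $-q_i$. The conjugation relations for the $K_i$ follow from the definition of $\Gamma$, and the relation for $[E_i,F_j]$ follows from \eqref{delta}. Consider the $k$-th term of a Serre relation, and set $n:=1-a_{i,j}$. Its coefficient changes by $(-1)^{k(n-k)}$, and reordering the $\gamma$'s or $\delta$'s contributes $(-1)^{ka_{i,j}}$. The product is $(-1)^{k(1-k)}=1$. Hence $\Psi$ exists.

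In $\U_{-q}$, we have $\ad(E_j)(x)=E_jx-(-q)^{(\alpha_j,\beta)}xE_j$ for $x$ of degree $\beta\in Q$. By \eqref{delta} and induction, $\Psi(X_i)=X_i\otimes\delta_{j_1}\cdots\delta_{j_s}\delta_{\tau(i)}$. The formula for $\Psi(B_i)$ now follows from $-\sigma_i=\delta_i\gamma_i$.
\end{proof}

Let $D\subset\Gamma$ be the subalgebra generated by all $\gamma_i^{\pm1}$ and by $\sigma_\mu$ ($\mu\in Q^\theta$). We grade it by $\Lambda$, with $\deg\gamma_i=-\pi(\alpha_i)$ and $\deg\sigma_\mu=0$. The $z_i$ are central in $D$.

Let $C$ be the algebra generated by $\gamma_j$ ($j\in\Is$), with the additional relations $\gamma_j^2=1$. It is a twisted group algebra of $(\Z/2\Z)^{\Is}$. Its irreducible modules have dimension $2^r$, where
\begin{equation}\label{r}
2r=\text{the rank of }(a_{i,j})_{i,j\in\Is}\text{ over }\Z/2\Z.
\end{equation}

\begin{lem}
There is a graded $D$-module $\bbS=\bigoplus_{\lm\in\Lambda}\bbS_\lm$ such that each $z_i$ acts by $1$, each $\sigma_\mu$ acts on $\bbS_\lm$ by $(-1)^{\lm(\mu)}$, and each $\bbS_\lm$ is an irreducible $C$-module.
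\end{lem}

\begin{proof}
By Lemma \ref{kernel}, the degree zero part $D_0$ is the tensor product of the algebra generated by $\gamma_j^{\pm1}$ ($j\in\Is$), the Laurent polynomial ring in $z_i$ ($i\in I'$), and the group algebra of $Q^\theta/2Q^\theta$. For $\lm\in\Lambda$, make an irreducible $C$-module into a $D_0$-module by $z_i=1$ and $\sigma_\mu=(-1)^{\lm(\mu)}$. Place it in degree $\lm$, and induce it to $D$. Each nonzero graded piece of $D$ is generated over $D_0$ by an invertible monomial $\gamma_\nu$. So each nonzero graded piece of the induced module is a sign twist of the given $C$-module. Take the direct sum over representatives $\lm$ of $\Lambda/\pi(Q)$.
\end{proof}

For a $\Ui$-module $M$ of type $1$, set
$$
\clT(M):=\bigoplus_{\lm\in\Lambda}M_\lm\otimes\bbS_\lm.
$$
By Lemma \ref{Psi}, $\Psi$ induces a homomorphism $\Ui_{-q}\to\Ui\otimes\End\bbS$. It sends $B_i$, $E_i$, $K_\mu$ to $B_i\otimes\gamma_i$, $E_i\otimes\delta_i$, $K_\mu\otimes\sigma_\mu$, respectively. This makes $\clT(M)$ into a $\Ui_{-q}$-module of type $1$. Exchanging $q$ and $-q$, and using the same $\bbS$, we get a functor $\clT'$ in the opposite direction.

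Both functors are exact and commute with the twists by $\Sigma$. They change the eigenvalues of $B_j$, $j\in\Is$, at most by signs. Replacing $q_j$ by $-q_j$ changes $[l;0]_j$ into $[-l;0]_j$, and $(-q_j)^{2\Z+1}=-q_j^{2\Z+1}$. Hence \emph{$\clT$ and $\clT'$ send nonclassical modules to spin modules, and spin modules to nonclassical modules.}

\begin{lem}\label{composite}
On modules with weights in a fixed coset $\lm_0+\pi(Q)$, the functor $\clT'\clT$ is a nonempty finite direct sum of functors $M\mapsto M^s$, $s\in\Sigma$. The same holds for $\clT\clT'$.
\end{lem}

\begin{proof}
We have $\clT'\clT(M)=\bigoplus_\lm M_\lm\otimes\bbS_\lm\otimes\bbS_\lm$. The operators $g_i:=\gamma_i\otimes\gamma_i$ commute, so they define an action $\nu\mapsto g_\nu$ of $Q$ on $\bigoplus_\lm\bbS_\lm\otimes\bbS_\lm$. On this space, $\sigma_\mu\otimes\sigma_\mu=1$. Hence $B_i$, $E_i$, $K_\mu$ act by $B_i\otimes g_i$, $E_i\otimes g_i\inv$, $K_\mu\otimes1$. Moreover, $g_{\nu_i}\inv=z_i\otimes z_i=1$.

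Choose a basis of $\bbS_{\lm_0}\otimes\bbS_{\lm_0}$ consisting of joint eigenvectors $y$ of the involutions $g_j$, $j\in\Is$, with eigenvalues $s(y)\in\Sigma$. For $\lm=\lm_0-\pi(\nu)$ with $\nu\in\sum_{i\notin\Is}\Z\alpha_i$, set $y_\lm:=g_\nu y$. This does not depend on the choice of $\nu$, by Lemma \ref{kernel}. The maps $M_\lm\ni u\mapsto u\otimes y_\lm$ give a natural isomorphism $\bigoplus_yM^{s(y)}\simeq\clT'\clT(M)$.
\end{proof}

\subsection{Classification}
Let $\Irr\frk$ be the set of isomorphism classes of finite-dimensional irreducible $\frk$-modules. Let $\Irr_{\rm sp}\frk$ be the subset of spin modules, understood to be empty if $\Is=\emptyset$.

\begin{theo}\label{main C}
Suppose that $\frk$ is semisimple, and that either $\Is=\emptyset$ or \eqref{star} holds.
\begin{enumerate}
\item Every finite-dimensional $\Ui$-module is completely reducible.
\item If $\Is=\emptyset$, then every module of type $1$ is a classical weight module.
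\item If \eqref{star} holds, then $\Sigma$ acts freely on the isomorphism classes of irreducible nonclassical modules, and $M\mapsto\ol{\clT(M)}$ induces a bijection from the set of orbits to $\Irr_{\rm sp}\frk/\Sigma$. The modules corresponding to $V\in\Irr_{\rm sp}\frk$ have dimension $2^{-r}\dim V$, with $r$ as in \eqref{r}.
\end{enumerate}
Consequently, the finite-dimensional irreducible $\Ui$-modules are parametrized by
$$
\Hom(Q^\theta,\{\pm1\})\times\Bigl(\Irr\frk\ \sqcup\ \bigl(\Sigma\times(\Irr_{\rm sp}\frk/\Sigma)\bigr)\Bigr).
$$
\end{theo}

\begin{proof}
By Subsection \ref{signs}, it suffices to consider modules of type $1$. If $\Is=\emptyset$, these are all specializable by Theorem \ref{lattice}, and Theorem \ref{main A} gives everything. So assume \eqref{star}. By the same two theorems, spin modules are completely reducible classical weight modules.

(1) We show that an extension of two irreducible modules of type $1$ splits. We may assume that all weights lie in one coset of $\pi(Q)$. By Proposition \ref{dichotomy}, there are three cases. If both are classical weight modules, then the extension is specializable, so it splits. If exactly one is nonclassical, it splits by the first assertion of Lemma \ref{strings}.

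If both are nonclassical, then $\clT$ sends the sequence to a sequence of spin modules, which splits. Hence its image under $\clT'\clT$ splits. By Lemma \ref{composite}, a twist of the original sequence is a direct summand of this image. So the original sequence splits.

(3) Let $M$ be irreducible and nonclassical. By Lemma \ref{strings} (2), the spectra of $B_j$ and $-B_j$ on $M$ are disjoint for each $j\in\Is$. Hence $\Sigma$ acts freely. It also follows that, on $\clT(M)$, the involution $1\otimes\gamma_j$ is a polynomial in $B_j\otimes\gamma_j$.

An endomorphism of $\clT(M)$ therefore preserves the weight spaces and commutes with $C$. So it has the form $\bigoplus_\lm\varphi_\lm\otimes1$. Since the $\gamma_i$ and $\delta_i$ are invertible, $\bigoplus_\lm\varphi_\lm$ is an endomorphism of $M$, hence a scalar. As $\clT(M)$ is completely reducible, it is an irreducible spin module. Its dimension is $2^r\dim M$.

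If $M_1,M_2$ are irreducible and $\clT(M_1)\simeq\clT(M_2)^s$, then $M_1$ and $M_2$ lie in the same orbit, by Lemma \ref{composite}. Conversely, let $N$ be an irreducible spin module over $\Ui_{-q}$. Choose an irreducible submodule $M\subset\clT'(N)$. It is nonclassical, and $\clT(M)\subset\clT\clT'(N)$ is a twist of $N$ by Lemma \ref{composite}. Thus $\clT$ gives a bijection on orbits. Finally, Theorem \ref{main A} and Proposition \ref{dichotomy} identify the irreducible spin modules over $\Ui_{-q}$ with $\Irr_{\rm sp}\frk$, compatibly with $\Sigma$.
\end{proof}

\begin{rem}
In type AI, we recover the parametrization in \cite{IK05}. In type G, we have $r=1$, and the two $2$-dimensional irreducible modules of $\frk=\frsl_2\oplus\frsl_2$ give eight nonclassical characters. For $(E_8,\frso_{16})$, we have $r=4$, and the vector representation gives $2^8$ nonclassical characters. These counts agree with \cite{S26}.
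\end{rem}

\section{Complete reducibility}\label{CR}

\subsection{The criterion}

\begin{theo}\label{main B}
All finite-dimensional $\Ui$-modules are completely reducible if and only if $\frk$ is semisimple and $(\g,\frk)$ is neither $(F_4,\frsp_6\oplus\frsl_2)$ nor $(\frso_{2n+1},\frso_p\oplus\frso_{2n+1-p})$ with $3\le p\le n$.
\end{theo}

By the table of Satake diagrams, this condition is exactly the hypothesis of Theorem \ref{main C}. It remains to construct a nonsplit extension in each of the other cases.

Suppose first that $\frk$ is not semisimple. In the proof of Theorem \ref{main A}, take $\lm=0$, and let $z$ act by $f_0\inv(0)+\epsilon$ with $\epsilon^2=0$. This gives a homomorphism $\chi_0+\epsilon\partial:\Ui\to\bbF[\epsilon]$ with $\partial(Z)\ne0$. By Steps 2 and 3 of that proof, $\chi_0$ takes values in $\bbK$. Compose $\partial$ with a $\bbK$-linear map $\bbF\to\bbK$ which does not kill $\partial(Z)$. We obtain a self-extension of $\chi_0$ on which $Z$ is not diagonalizable, so it does not split.

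In the remaining cases, $q_j=t:=q^2$ for the long vertices $j$. For such $j$ we abbreviate $[l;n]_j$ to $[l;n]$. Set
$$
c_k:=[\sqrt{-1}\,t^k;0]=c_{-k}\quad(k\in\tfrac12+\Z),\qquad c:=c_{1/2}.
$$
The $c_k$ with $k>0$ are distinct, and $P_{j,1}(x,c)=(x-c)(x-c_{3/2})$. By \eqref{Serre}, the subalgebra generated by the $B_j$ with $j\in\Is$ long, which is of type AI, has a character $\chi:B_j\mapsto c$.

Let $j\in\Is$ be long, and $a$ an eigenvector of $B_j$ with eigenvalue $b=[l;0]$. Let $u_+$ and $u_-=F_ju_+$ span the vector representation of the $j$-th copy of $U_t(\frsl_2)$. On the span of $a\otimes u_\pm$, the element $B_j$ has the matrix $\left(\begin{smallmatrix}t\inv b&1\\1&tb\end{smallmatrix}\right)$. Its eigenvalues are $[l;\pm1]$, and
\begin{equation}\label{tensor}
(B_j-[l;-1])(a\otimes u_\pm)=a\otimes(u_\mp+l^{\mp1}u_\pm).
\end{equation}

\subsection{$(F_4,\frsp_6\oplus\frsl_2)$}
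Here $\Is=I$, the vertices $1,2$ are long, and \eqref{Serre} is a complete set of relations.

Let $A:=\chi\otimes\bbK^3$, where $\bbK^3$ is the vector representation of $U_t(\frsl_3)$. Let $a_1,a_2$ be the actions of $B_1,B_2$ on $A$. Then $P_{2,1}(c,a_2)=0$. The third coordinate $\varphi\in A^*$ satisfies $\varphi a_1=c\varphi$ and $\varphi a_2\ne c\varphi$.

Let $N$ be the irreducible module over the copy of $U_q(\frsl_3)$ at the vertices $3,4$ with highest weight vector $w$ such that $K_3w=q^2w$ and $K_4w=w$. The actions $n_3,n_4$ of $B_3,B_4$ satisfy
$$
n_4w=0,\qquad n_3^3w=(q+q\inv)^2n_3w\ne0.
$$
Define operators on $A\oplus N$ by
$$
B_i(a,x):=\begin{cases}(a_ia,\ cx)&(i=1,2),\\(0,\ n_i(x+\varphi(a)w))&(i=3,4).\end{cases}
$$

The relations between $B_1$ and $B_2$ hold on each summand. Those between $B_3$ and $B_4$ hold because these operators are simultaneously conjugate to $0\oplus n_3$ and $0\oplus n_4$. The operator $B_4=0\oplus n_4$ commutes with $B_1$ and $B_2$, and $B_1B_3=cB_3=B_3B_1$. Since $B_2B_3=cB_3$, we have
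$$
P_{2,1}(\mathsf L_2,\mathsf R_2)B_3=B_3P_{2,1}(c,B_2)=0.
$$
Finally, $Y:=[B_3,B_2]=B_3(B_2-c)$ kills $N$ and has image $\bbK n_3w$. Hence $YB_3=0$, and
$$
P_{3,2}(\mathsf L_3,\mathsf R_3)Y=(B_3^2-(q+q\inv)^2)Y=0.
$$
So $A\oplus N$ is a $\Ui$-module with submodule $N$. The operator $Y$ is nonzero, but it vanishes on $N$ and on the quotient. Thus the extension does not split.

\subsection{$(\frso_{2n+1},\frso_p\oplus\frso_{2n+1-p})$}
Here $I_\circ=\{1,\dots,p\}$. Suppose first that $p=n$. By \eqref{Serre}, the assignment $B_j\mapsto c$ ($j<n$), $B_n\mapsto x$ defines a surjection $\Ui\to\bbK[x]$; compare the characters in \cite{S26}. A Jordan block gives a nonsplit extension.

Now let $m:=n-p\ge1$, so that $\Is=\{1,\dots,p-1\}$. Let $\Ui_{\rm s}$ be the subalgebra generated by $B_1,\dots,B_{p-1}$. There is a homomorphism $\Ui\to\Ui_{\rm s}$ which fixes these elements and equals the counit on the other generators. Indeed, the only relations in (U3) to be checked are the Serre relations between a vertex in $\Is$ and one outside. They have nonzero weight, so each of their terms is sent to zero.

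Let $V$ be the vector representation of $\U$. For $i\le p+1$, choose vectors $v_i,w_i$ of weights $\epsilon_i,-\epsilon_i$, normalized by $v_{i+1}=F_iv_i$ and $w_i=F_iw_{i+1}$ for $i\le p$. Write $V=V_+\oplus V_0\oplus V_-$. Here $V_+$ is spanned by $v_1,\dots,v_p$, $V_-$ by $w_1,\dots,w_p$, and $V_0$ is the vector representation of $\U_\bullet$.

Regard the $\Ui_{\rm s}$-module $A:=\chi\otimes V_+^{\otimes m}$ as a $\Ui$-module through the homomorphism above. By the computation preceding \eqref{tensor}, $B_{p-1}$ is diagonalizable on $A$, with eigenvalues among $c_{1/2},\dots,c_{m+1/2}$. The eigenspace $A^{\rm top}$ for $c_{m+1/2}$ is nonzero. Set $l:=\sqrt{-1}\,t^{m+1/2}$.

\begin{prop}
The $\Ui$-module $A\otimes V$ is not completely reducible.
\end{prop}

\begin{proof}
\emph{Step 1: the action of $B_p$.} The algebra generated by $\U_\bullet$ and $B_p$ is a right coideal, being the $\imath$quantum group of the subdiagram $\{p,\dots,n\}$. It acts on $A$ by the counit. So it acts on $A\otimes V$ through the second factor.

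We can take $X_p=\ad(E_*)(E_p)$, where $E_*:=E_{p+1}\cdots E_{n-1}E_n^2E_{n-1}\cdots E_{p+1}$. In the expansion of $X_p$, only the term $E_*E_p$ acts nontrivially on $w_p$. Only the term $t^{1-2m}E_pE_*$ acts nontrivially on $w_{p+1}$; its coefficient is the product of $2m-1$ factors $-t\inv$ and one factor $-1$. Since $K_p\inv w_p=tw_p$ and $K_p\inv w_{p+1}=t\inv w_{p+1}$, there is $\beta\ne0$ such that
$$
B_pv_p=v_{p+1},\qquad B_pw_p=t^{2m+1}\beta v_{p+1},\qquad B_pw_{p+1}=\beta v_p+w_p.
$$
Also, $B_p$ kills $v_i$ and $w_i$ for $i<p$.

Set $W:=A\otimes(V_+\oplus V_-)$. It is a $\Ui_{\rm s}$-submodule on which $\U_\bullet$ acts trivially. For $x\in W$, we have $B_px=y(x)\otimes v_{p+1}$, where
$$
y:=1\otimes(v_p^*+t^{2m+1}\beta w_p^*):W\to A.
$$
Let $N$ be the largest $\Ui_{\rm s}$-submodule of $W$ contained in $\Ker y$. It is a $\Ui$-submodule of $A\otimes V$.

\emph{Step 2: the projection $N\to A\otimes V_+$ is bijective.} Let $x=\sum_{i\le k}a_i\otimes w_i$ with $a_k\ne0$. The $w_p$-component of $B_{p-1}\cdots B_kx$ is $a_k$, so $x\notin N$. Hence the projection is injective.

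The annihilator of $N$ in $W^*$ is the right $\Ui_{\rm s}$-module $Y$ generated by $Y_0:=A^*\circ y$. For $j<p-1$, the map $y$ commutes with $B_j$, so $Y_0B_j\subset Y_0$. If $a^*\in A^*$ is an eigenvector of $B_{p-1}$, then $a^*\circ y$ is killed by a quadratic polynomial in $B_{p-1}$. Thus $Y_0B_{p-1}^2\subset Y_0+Y_0B_{p-1}$.

Filter $Y$ by the length of words in the $B_j$. The associated graded space is a right module over the negative part of $U_t(\frsl_p)$. It is generated by $Y_0$, which is killed by $F_1,\dots,F_{p-2}$ and $F_{p-1}^2$. These relations present a fundamental module of dimension $p$. Hence $\dim Y\le p\dim A$, that is, $\dim N\ge p\dim A$. So the projection is bijective.

\emph{Step 3.} By \eqref{tensor}, the eigenspace of $B_{p-1}$ on $W$ for $[l;1]=c_{m+3/2}$ is
$$
A^{\rm top}\otimes v\ \oplus\ A^{\rm top}\otimes w,\qquad v:=v_{p-1}+lv_p,\quad w:=w_{p-1}+l\inv w_p.
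$$
Since $l^2=-t^{2m+1}$, its intersection with $\Ker y$ is $A^{\rm top}\otimes(\beta v+w)$. By Step 2, the eigenvalue $c_{m+3/2}$ occurs in $N$. Hence, for some nonzero $a\in A^{\rm top}$, the module $N$ contains
$$
x:=a\otimes(\beta v+w)=(B_{p-1}-[l;-1])B_p(a\otimes w_{p+1}).
$$
A $\Ui$-linear projection $A\otimes V\to N$ would kill $A\otimes V_0$, because $\U_\bullet$ acts trivially on $N$. It would then kill the nonzero vector $x\in N$, which is impossible.
\end{proof}

This completes the proof of Theorem \ref{main B}.

\end{document}
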